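\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\mG}{\mathsf G}
\newcommand{\mQ}{\mathsf Q}
\newcommand{\mU}{\mathsf U}
\newcommand{\mD}{\mathsf D}
\newcommand{\bS}{\mathbf S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ve}{\mathrm v}
\newcommand{\ed}{\mathrm e}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\convd}{\xrightarrow{\ \mathrm d\ }}

\title{Scaling limits of random graphs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $g\ge1$. We show that a uniform connected graph on $n$ labelled vertices that embeds in the orientable surface of genus $g$ converges, at scale $n^{1/4}$, to the Brownian surface of genus $g$ in the Gromov--Hausdorff--Prokhorov sense. The scaling constant does not depend on $g$. In particular, the diameter and the face-width have order $n^{1/4}$. The same limit holds for uniform maps and uniform non-separable maps of genus $g$. The main step is a law of large numbers for first-passage percolation on vertex-weighted $3$-connected cores of positive genus.
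\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Random graphs embeddable in a surface}

A connected graph is a metric space, and giving each vertex the same mass makes it a measured metric space. For a large random graph one would like to know whether this space has a limit once distances are rescaled. For uniform quadrangulations of the sphere the limit is the Brownian sphere \cite{LG,Mie13}. For uniform bipartite quadrangulations of genus $g$, Bettinelli and Miermont \cite{BM} proved convergence to the \emph{Brownian surface} $\bS_g$. These proofs start from bijections that make use of the embedding.

A graph that is only required to be \emph{embeddable} in a surface has no comparable encoding. Such graphs were counted asymptotically by Gim\'enez and Noy \cite{GN} in the planar case, and by Chapuy, Fusy, Gim\'enez, Mohar and Noy \cite{CFGMN} and Bender and Gao \cite{BG} in higher genus. Our main result determines their shape. Let $\mG_n$ be uniform among the connected simple graphs on $\{1,\dots,n\}$ that embed in the closed orientable surface of genus $g$. Let $d_{\mG_n}$ be its graph distance and $\mu_{\mG_n}$ the uniform law on its vertices.

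\begin{theorem}\label{te:graphs}
There is a constant $a>0$ such that for every $g\ge1$
\[
 \bigl(\mG_n,\ a\,n^{-1/4}d_{\mG_n},\ \mu_{\mG_n}\bigr)\convd \bS_g
\]
in the Gromov--Hausdorff--Prokhorov sense as $n\to\infty$.
\end{theorem}

The \emph{face-width} of an embedding is the least number of times that a non-contractible closed curve meets the graph. The face-width of a graph of genus $g$ is the maximum over its embeddings of genus $g$.

\begin{corollary}\label{co:width}
For $g\ge1$, the diameter of $\mG_n$ multiplied by $an^{-1/4}$ converges in law to the diameter of $\bS_g$. The face-width of $\mG_n$ divided by $n^{1/4}$ is bounded away from $0$ and $\infty$ in probability.
\end{corollary}

\subsection{Universality of Brownian surfaces}

The proof covers a general family of decorated $3$-connected maps, described in Proposition~\ref{pro:decorated}. As a second application, we extend to every genus the scaling limit of uniform planar maps by Bettinelli, Jacob and Miermont \cite{BJM}, and that of non-separable planar maps by Stufler \cite{Stu26}.

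\begin{theorem}\label{te:maps}
Let $g\ge1$, and let $\mathsf M_n$ be uniform among all rooted maps of genus $g$ with $n$ edges, or among the non-separable ones. Equip it with the graph distance and the stationary distribution. In each case there is a constant $a'>0$, independent of $g$, such that $(\mathsf M_n,a'n^{-1/4}d_{\mathsf M_n},\mu_{\mathsf M_n})\convd\bS_g$.
\end{theorem}

The scaling constants come from subadditivity, and we do not compute them. We use $g\ge1$ throughout, both to single out the core and in the counting estimates. Neither the sphere nor non-orientable surfaces are treated here.

The closest earlier results on graphs concern the plane. Chapuy, Fusy, Gim\'enez and Noy \cite{CFGN} showed that random planar graphs have diameter $n^{1/4+o(1)}$. Albenque, Fusy and Leh\'ericy \cite{AFL} and Stufler \cite{Stu24} proved that cubic planar graphs converge to the Brownian sphere. In positive genus, subsequential limits of toroidal triangulations were obtained in \cite{BHL}, and logarithmic lower bounds for the face-width of random maps in \cite{BGR}.

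We now outline the proof. The graph $\mG_n$ consists of a $3$-connected core of genus $g$ with small planar pieces attached. As in \cite{AFL,Stu24}, its metric is a first-passage percolation metric on the core. The core carries a weight $t\ne1$ per vertex, so uniform quadrangulations cannot serve as a reference model. In Section~\ref{sec:quad} we therefore extend \cite{BM} to quadrangulations with weight $t$ per black vertex, using Le Gall's re-rooting argument \cite{LG}.

Sections~\ref{sec:core} and~\ref{sec:fpp} show that passage times in the core are asymptotically proportional to distances in the quadrangulation. We borrow from Curien and Le Gall \cite{CLG} and Leh\'ericy \cite{Leh} the idea of applying subadditivity to crossing times of strips in a half-plane. Those papers rely on the explicit law of Krikun's skeleton decomposition \cite{Kri} of uniform planar maps. Here no such formulas are used, and there are two further difficulties.
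\begin{itemize}
\item Membership of the core is not a local property. We handle this by assigning to a piece of a map its largest passage time over all maps that contain it. This quantity is subadditive by construction.
\item The surface has handles. We compare the two metrics only below the scale of the systole, where all strips but one are forests, and then chain the estimates along geodesics.
\end{itemize}

Finally, the core sizes in the graph and in the quadrangulation have different laws. In Section~\ref{sec:transfer} we pass between them with the common-core transfer method of Stufler \cite{Stu26}, which rests on Wiener's Tauberian theorem. Masses are handled by the exchangeability argument of Addario-Berry and Wen \cite{ABW}. Section~\ref{sec:main} deduces the main results.

\subsection*{Notation}
We write $\ve(\cdot)$ and $\ed(\cdot)$ for numbers of vertices and edges. The letters $c,C$ denote positive constants that may change from line to line. ``With high probability'' (w.h.p.) means with probability tending to one, and $o_p$, $O_p$ have their usual meaning. Convergence of measured metric spaces is in the Gromov--Hausdorff--Prokhorov sense.

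\section{Limiting spaces of weighted quadrangulations}\label{sec:quad}

\subsection{Encoding and the Brownian surface}

Maps are cellular embeddings in closed oriented surfaces. Quadrangulations are bipartite and come with a proper black and white colouring. The \emph{radial map} $Q(M)$ of a map $M$ has a black vertex for each vertex of $M$, a white vertex for each face, and an edge for each corner. This gives a bijection between maps with $n$ edges and quadrangulations with $n$ faces. A quadrangulation is rooted by distinguishing an edge. We write $d$ for its graph distance and $\sys(Q)$ for the length of a shortest non-contractible closed walk. Thus $M$ has face-width $\sys(Q(M))/2$.

A \emph{labelled} map has integer vertex labels $\ell$, defined up to a common shift, which differ by at most one along edges. It also has a black and white colouring that changes along an edge exactly when the label does.

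Let $U$ be a labelled one-face map of genus $g$ with $n$ edges, rooted at a corner. Draw an \emph{arc} from each corner to the next corner around the face with a smaller label. Join the corners of minimal label to a new vertex $v_*$ instead. The arcs form a rooted quadrangulation $Q$ of genus $g$ with $n$ faces. The correspondence $U\mapsto(Q,v_*)$ is a bijection, and
\[
 d(v,v_*)=\ell(v)-\min\ell+1,
\]
see \cite{CMS}. Following arcs from a corner of label $l$ gives a geodesic to $v_*$, which we call its \emph{chain}. After $i$ steps the chain is at the first subsequent corner of label $l-i$.

The \emph{kernel} of $U$ is what remains after repeatedly deleting leaves. It arises from a \emph{scheme}, a one-face map with minimal degree at least three, by replacing edges with paths called \emph{branches}. A labelled plane tree is attached at each corner of the kernel.

Start from a uniform corner of the scheme and go around the face in unit time. Record the label, the distance to the kernel, and the number of kernel corners passed. Together with the scheme, the branch lengths and the position of the root, this is the \emph{code} of $U$. We divide labels by $n^{1/4}$ and lengths by $n^{1/2}$.

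For uniform $U$ the code converges in law \cite{Bet10}. The limit provides a continuous label function $Z$ on the circle $\mathbb R/\mathbb Z$. It also provides a relation $s\sim s'$, meaning that $s$ and $s'$ visit the same point of the limiting one-face map. Set
\[
 D^\circ(s,s')=Z_s+Z_{s'}-2\max\Bigl(\min_{[s,s']}Z,\ \min_{[s',s]}Z\Bigr).
\]
Let $D^*$ be the largest pseudo-metric below $D^\circ$ that vanishes on $\sim$. The scaling limit $\bS_g$ of uniform quadrangulations is, up to a normalising factor, the quotient of the circle by $D^*$ with the image of Lebesgue measure. This is the construction from a continuous unicellular map in \cite{BM}. The measure has full support and no atoms, and $\bS_g$ is almost surely homeomorphic to the surface of genus $g$ \cite{Bet12}. Since $v_*$ is a uniform vertex, independent uniform times $\sigma,\sigma'$ satisfy
\begin{equation}\label{eq:reroot}
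 D^*(\sigma,\sigma')\overset{\mathrm d}{=}Z_\sigma-\min Z .
\end{equation}

\subsection{Weighted trees}

Fix $t>0$ and put $t_\bullet=t$, $t_\circ=1$. Set $n_{ab}=1$ for equal colours $a,b$, and $n_{ab}=2$ otherwise. Count labelled plane trees with root colour $a$, with weight $y$ per edge and $t_b$ per non-root vertex of colour $b$. Their generating series satisfy
\[
 R_a=\Bigl(1-y\sum_b n_{ab}t_bR_b\Bigr)^{-1}.
\]
By the Drmota--Lalley--Woods theorem \cite[Thm.~VII.6]{FS}, both series have a unique dominant singularity $y(t)$ of square-root type, and the Jacobian of the system has spectral radius one there. From now on $y=y(t)$.

Normalising the weights gives two-type Galton--Watson trees $\tau_\bullet,\tau_\circ$ with geometric numbers of children. Their mean matrix
\[
 m_{ab}=y\,n_{ab}R_aR_bt_b
\]
is conjugate to the Jacobian, so they are critical. Given the colours, the non-zero label increments are independent fair signs.

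Let $h$ be the right Perron vector of $m$. The \emph{spine walk} changes colour according to $m_{ab}h_b/h_a$, and adds a fair sign to its label at each change. Its stationary colour law is proportional to $t_ah_a^2$.

We use Miermont's invariance principle \cite[Thms.~1 and~3]{Mie08}. For a sequence of independent copies of $\tau_a$, the rescaled height process, label process and tree index converge jointly. Up to constant factors, the limits are reflected Brownian motion, the head of the Brownian snake that it drives, and its local time at zero. Only the last factor depends on $a$. Moreover, the vertices of each colour are asymptotically evenly spread along the sequence.

Write $|\tau|$ for the number of edges. Then $\PP(|\tau_a|=j)\sim c_aj^{-3/2}$. For $k$ independent trees with arbitrary root colours and $m\ge1$,
\begin{equation}\label{eq:size}
 \PP(\text{total size}\le m)\le e^{-ck/\sqrt m},\qquad
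 \PP(\text{total size}=m)\le C\min\Bigl(\frac k{m^{3/2}},\ \frac{e^{-ck/\sqrt m}}{k^2}\Bigr)\le\frac Cm .
\end{equation}
The first bound holds because no tree may exceed size $m$. The bound $Ck/m^{3/2}$ is the local large deviation estimate \cite[Thm.~2.4]{Ber}. For the remaining one, apply the first bound to half of the trees and the local limit theorem to the other half.

Give the root of $\tau_a$ the label $0$. Let $K_r$ count the vertices of label $-r$ that have no ancestor of that label. Then
\begin{equation}\label{eq:depth}
 \PP(K_r>0)\le Cr^{-2},\qquad \EE K_r\le C .
\end{equation}
Indeed, by the invariance principle $r^2$ independent trees avoid the label $-r$ with probability bounded below. The many-to-one formula gives $\EE K_r\le\max h/\min h$.

\subsection{Scaling limit}

Let $\mQ_n$ be a rooted quadrangulation of genus $g$ with $n$ faces, drawn with weight $t$ per black vertex. Give a rooted labelled one-face map of genus $g$ with $n$ edges the weight $y^n\prod_vt_v$. Let $u_n$ be the total weight, and let $\mU_n$ be drawn proportionally to weight. Put
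\[
 \beta=\tfrac52(g-1)-1\ge-1 .
\]

\begin{proposition}\label{pro:quad}
There is $a_t>0$, independent of $g$, such that $(\mQ_n,a_tn^{-1/4}d)$ with its stationary distribution converges in law to $\bS_g$. At this scale, the uniform laws on the black vertices and on the white vertices are at Prokhorov distance $o_p(1)$ from the stationary distribution.

Moreover, $u_n\sim cn^{\beta+2}$, the proportion of black vertices converges in probability to a constant, and the quadrangulation encoded by $\mU_n$ has total variation distance $o(1)$ from $\mQ_n$.
\end{proposition}

\begin{proof}
We first show that the code of $\mU_n$ has a limit which, up to a change of units, does not depend on $t$.

\emph{The kernel.} Sum over the attached trees without restricting their sizes. A branch from colour $a$ to colour $b$ then has weight $h_a/(t_bh_b)$ times its probability under the spine walk. Given its number of colour changes, the label of this walk is a simple random walk, and that number is exponentially concentrated. Hence branches of length $k$ and total increment $l$ have weight
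\[
 c\,h_ah_b\,k^{-1/2}\bigl(e^{-l^2/(2vk)}+o(1)\bigr)
\]
for some $v>0$, uniformly in $l$ of the appropriate parity. Their labels converge to Brownian bridges, and their colours are evenly spread.

A kernel with $k$ edges carries $2k$ independent trees, whose sizes must add up to $n-k$. A rooted scheme with $E$ edges contributes a further factor $2n/(2E)$ for the choice of the root.

Fix a spanning tree of the scheme, and sum over all labels with the branch lengths $k_e$ fixed. By \eqref{eq:size}, the contribution to $u_n$ is at most $Ce^{-ck/\sqrt n}\prod k_e^{-1/2}$, with the product taken over the $2g$ edges outside the spanning tree. Summing over the lengths gives $O(n^{(E-g)/2})$. So only trivalent schemes matter, for which $E=6g-3$. The same bound shows that each $k_e/\sqrt n$ is tight in $]0,\infty[$. The rescaled labels of the nodes are tight as well, since they are sums of increments along the spanning tree.

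On compact sets we apply the local limit theorems for the branches and for the total size. Each of the $4g-2$ nodes contributes a factor $t_ah_a^3$, which averages to a constant over the parities of the labels. This proves $u_n\sim cn^{\beta+2}$. It also shows that the scheme, the rescaled lengths $x_e$ and the rescaled increments $l_e$ have a limiting density proportional to
\[
 f\Bigl(2\sum_ex_e\Bigr)\prod_e x_e^{-1/2}e^{-l_e^2/(2vx_e)} .
\]
Here $f(x)$ is the density at $1$ of a $1/2$-stable subordinator at time $x$.

\emph{The trees.} Before conditioning on the size, the trees with black roots and those with white roots form two independent sequences, interleaved in asymptotically constant proportions. By the invariance principle they converge to a Poisson process of Brownian snake excursions along the kernel, with both colours evenly spread along the contour.

Now condition on the size, and omit the last fraction $\delta$ of the corners. By the local limit theorem for the omitted trees, the remaining trees have a bounded density with respect to their unconditioned law. This density converges to a continuous function of their rescaled total size. Omitting the first half of the corners instead shows that the trees in the last fraction $\delta$ are negligible as $\delta\to0$. Hence the forest converges to the Poisson forest conditioned on total duration one.

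\emph{The constants.} Choose the units of label, height and kernel length so that the Poisson forest has its standard normalisation. Only the parameter $v$ remains. Apply the preceding analysis to plane trees with two marked corners and size in $[n,2n]$, letting the path between the marks play the role of the kernel. The same $v$ occurs. By the invariance principle, the limit is a Brownian snake excursion with a marked time, whatever the value of $t$. So $v$ does not depend on $t$. The limiting code is therefore the one for $t=1$, and the units do not involve $g$.

\emph{The metric.} The chains of two corners merge at the latest one level below the least label between them. Hence the rescaled distance functions on the circle are tight, and any subsequential limit $D$ satisfies $D\le D^\circ$. Also $D$ vanishes on $\sim$. Within a tree this holds as for the sphere \cite{LG}. On the kernel it holds because each point is approximated by a kernel vertex, which the contour visits from each side. Thus $D\le D^*$.

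Given the quadrangulation, $v_*$ has law proportional to $1/t_v$. Take two further independent vertices from this law. Their distance is distributed like the distance from one of them to $v_*$. Since both colours are evenly spread, they correspond in the limit to independent uniform times. So $D$ also satisfies \eqref{eq:reroot}. Together with $D\le D^*$ and continuity, this forces $D=D^*$.

The claims on the measures and on the proportion of black vertices follow from the even spread. Finally, the encoded quadrangulation has the law of $\mQ_n$ biased by $\sum_v1/t_v$. Divided by $n$, this sum is bounded above and below and converges in probability to a constant.
\end{proof}

\subsection{Absence of short handles and bottlenecks}

Call a cycle \emph{short} if it has length two or four. In positive genus, a contractible short cycle bounds a unique disc. We say that it \emph{encloses} the vertices in the interior of this disc.

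\begin{lemma}\label{le:top}
\begin{enumerate}
\item $n^{1/4}/\sys(\mQ_n)=O_p(1)$.
\item For all $\eta,\theta>0$ there is $\delta>0$ such that the following holds with probability at least $1-\theta$ for large $n$. No vertex set of diameter at most $\delta n^{1/4}$ separates two vertices that are both at distance at least $\eta n^{1/4}$ from it.
\item The largest diameter $\varrho(\mQ_n)$ of a disc bounded by a short cycle is $o_p(n^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the convergence in Proposition~\ref{pro:quad} is almost sure. Sufficiently small loops in $\bS_g$ are contractible. Map the vertices of $\mQ_n$ to $\bS_g$ by an approximate isometry, the edges to geodesics, and the faces to null-homotopies. This defines a continuous map between two surfaces of genus $g$.

Every loop in $\bS_g$ is approximated by images of closed walks. So for large $n$ the map is surjective on fundamental groups. Surface groups are Hopfian, hence it is also injective on fundamental groups. Closed walks of small rescaled length have contractible images, and (1) follows.

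If (2) failed, then along a subsequence the separating sets would converge to a point $p$, and the two vertices to points different from $p$. Join these points by a path in $\bS_g\setminus\{p\}$. Walks approximating this path avoid the separating sets, which is a contradiction.

For (3), suppose that all vertices outside such a disc are within distance $s$ of its boundary. Then the fundamental group is generated by closed walks of length $2s+O(1)$. By (1), some vertex outside is therefore at distance of order $n^{1/4}$ from the boundary. By (2), no vertex inside is.
\end{proof}

\section{The $3$-connected core}\label{sec:core}

\subsection{Decomposition}

We use two theorems of Robertson and Vitray \cite{RV}; see also \cite[Ch.~5]{MT} and \cite{CFGMN}.
\begin{itemize}
\item A map of genus $g\ge1$ and face-width at least three has a unique non-planar $3$-connected component, its \emph{core}. The core has the same genus and face-width, and the rest of the map is embedded in discs.
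\item A $3$-connected graph with an embedding of genus $g$ and face-width at least $2g+3$ has genus $g$. It has no other embedding of genus $g$ except the mirror image.
\end{itemize}

A \emph{network} is a rooted non-separable planar map with at least two edges, with the root edge deleted. The ends of that edge are its \emph{poles}. A map $M$ as above arises from its core $\fc$ by replacing each edge with a network, and then inserting a rooted planar map in each corner. Assign each corner to the half-edge that follows it. Then $M$ is obtained by replacing each edge of $\fc$ with a \emph{patch}, that is, a network with one planar map for each of its half-edges. The patches may be chosen freely.

Call $Q=Q(M)$ \emph{admissible} if it has positive genus and $\sys(Q)\ge6$. Then $Q(\fc)$ is simple, and each of its $4$-cycles bounds a face. Each edge of $Q(\fc)$ corresponds to a bundle of parallel edges of $Q$. Keep the extreme edge of each bundle, on the side dictated by the above convention. This identifies $Q(\fc)$ with a submap of $Q$ whose faces are filled with the patches. The submap is isometric, because a bipartite filling cannot shorten distances on a $4$-cycle.

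A vertex of $Q$ belongs to $Q(\fc)$ if and only if no short cycle encloses it. Vertices inside patches are clearly enclosed. Conversely, suppose that a short cycle encloses $v\in Q(\fc)$. It can be pushed out of the patches without getting longer and without crossing $v$. The result is a closed walk in $Q(\fc)$ of length at most four that is non-contractible in the surface punctured at $v$. But every such walk is degenerate or bounds a face.

Let $\mathcal M$ and $\mathcal W$ count rooted planar maps and patches. The weight is $x$ per edge, and $t$ per vertex other than the root vertex or the poles. The block decomposition of planar maps gives
\[
 \mathcal M=1+(1+t)x\mathcal M^2+tx\mathcal M^2\mathcal W .
\]
The series $\mathcal M$ has its unique dominant singularity at $x=y(t)$, of type $3/2$. The singular expansion is locally uniform in $t$, with analytic coefficients; see \cite{CFGMN,CFGN}. The same then holds for $\mathcal W$. Its singular term does not vanish, because $\mathcal W\ge x\mathcal M^2$ coefficientwise.

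Let $z(t)$ be the value of $\mathcal W$ at $x=y(t)$. It is analytic in $t$. The number $X$ of edges of a patch drawn proportionally to its weight satisfies
\begin{equation}\label{eq:patch}
 \PP(X=j)\sim cj^{-5/2}.
\end{equation}

\subsection{Passage times}

Fix a random integer $w\ge1$ with a finite exponential moment. Give the edges of $Q$ independent positive integer \emph{marks} $\omega$ with $\PP(\omega\ge k)=\PP(w\ge k)^{1/2}$. Orient all edges from black to white. Each face of $Q(\fc)$ lies to the left of two opposite sides. Let the minimum of their marks be the weight of the corresponding edge of $\fc$. These weights are independent copies of $w$. Write $d^w$ for the first-passage metric that they define on $\fc$.

We extend $d^w$ to a pseudo-metric on $Q$ by means of a \emph{projection}. This sends each white vertex of $Q(\fc)$ to a neighbour in $Q(\fc)$, and all interior vertices of a patch to one and the same pole.

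Let $\Lambda(v)$ be the sum of the marks of the edges of $Q$ at $v$. For $v\in Q(\fc)$, the faces of $Q(\fc)$ at $v$ have total weight at most $\Lambda(v)$. So all their poles are within $d^w$-distance $\Lambda(v)$ of $v$. Therefore
\begin{equation}\label{eq:edge}
 d^w(u,v)\le\Lambda(u)+\Lambda(v)\qquad\text{for adjacent }u,v\in Q .
\end{equation}
In the other direction, $d\le2d^w$ on the vertices of $\fc$.

\begin{lemma}\label{le:paths}
There is $C>0$ such that w.h.p.\ every self-avoiding path $v_1,\dots,v_L$ in $\mQ_n$ satisfies $\sum_i\Lambda(v_i)\le C(L+\log n)$. In particular, $d^w\le C'(d+\log n)$ w.h.p.
\end{lemma}

\begin{proof}
We first bound degrees. Fix $L$ and $s\le4n$. Let $p$ be the probability that some self-avoiding path with $L$ vertices has degree sum $s$. For each quadrangulation with this property, fix such a path. One colour carries at least half of the degree sum. Regard the vertices of this colour as the faces of a map.

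In each such face on the path, insert a new vertex and join it to a non-empty set of corners. For a face of degree $k$ and colour $a$, the sum over all choices multiplies the weight by $c((1+yt_a)^k-1)$. The total factor is thus at least $c^Le^{\theta s}$ for some $\theta>0$. The new quadrangulations have at most $3n$ faces, and the total weight of all such quadrangulations is polynomial in $n$.

The path becomes a walk through all the new vertices. Each old vertex of degree $k$ is replaced by at most three vertices of degree at most $3k$. So simple random walk follows this walk with probability at least $(3s/L)^{-3L}$. The original quadrangulation is determined by the new one, the walk, and the positions of the new vertices in the walk. Hence
\[
 p\,c^Le^{\theta s}(3s/L)^{-3L}\le n^C8^L .
\]
This gives $p\le n^CC^Le^{-\theta s/2}$. So w.h.p.\ all degree sums are at most $C_0(L+\log n)$.

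On this event, simple random walk follows any given self-avoiding path with $L$ vertices with probability at least $e^{-C_0(L+\log n)}$. There are thus at most $ne^{C_0(L+\log n)}$ such paths. Chernoff's inequality for the marks and a union bound complete the proof.
\end{proof}

\subsection{Passage times of pieces}

Let $S$ be a finite vertex set of a marked map. Its \emph{structure} consists of the colours of its vertices, the cyclic lists of marked half-edges around them, and the information which of these half-edges are joined to each other. A \emph{host} of $S$ is an admissible marked quadrangulation of any positive genus, together with a projection and a copy of $S$ having the same structure. For $u,v\in S$ put
\[
 \Delta_S(u,v)=\sup\{d^w(u,v)\text{ in a host of }S\},\qquad\sup\emptyset=0 .
\]
The function $\Delta_S$ satisfies the triangle inequality and \eqref{eq:edge}, and it decreases as $S$ grows. In an admissible quadrangulation, $d^w\le\Delta_S$. The next lemma is a converse.

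\begin{lemma}\label{le:local}
Let $Q$ be admissible, and let $\Gamma$ be a path from $u$ to $v$ in its core, of weight $w(\Gamma)$. If $S$ contains all vertices within $d$-distance $\varrho(Q)+10$ of $\Gamma$, then $\Delta_S(u,v)\le w(\Gamma)$.
\end{lemma}

\begin{proof}
Let $Q'$ be a host of $S$. Let $N$ be the set of vertices within distance two of $\Gamma$, which is connected. The short cycles meeting $N$ are the same in $Q$ and $Q'$. Their discs in $Q$ lie in $S$, so they are also their discs in $Q'$.

Suppose that a short cycle of $Q'$ disjoint from $N$ encloses a vertex of $N$. Then it encloses all of $N$. So $N$ lies in the interior of a single patch of $Q'$, and $d^w(u,v)=0$ in $Q'$.

Otherwise, the same vertices of $N$ are enclosed in $Q$ and in $Q'$, and the same edges are selected from their bundles. Each edge of $\Gamma$ is then an edge of the core of $Q'$, with the same weight.
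\end{proof}

\section{First-passage percolation on the core}\label{sec:fpp}

\begin{theorem}\label{te:fpp}
There is $\chi\in[1/2,\infty[$, depending only on $t$ and the law of $w$, such that
\[
 \max_{u,v\in\mQ_n}|d^w(u,v)-\chi\,d(u,v)|=o_p(n^{1/4}).
\]
\end{theorem}

\subsection{The time constant}

Take a bi-infinite sequence of independent copies of $\tau_\bullet$ with root label $0$. List their corners in contour order, where a root with $k$ children has $k+1$ corners. Draw the arcs, and attach the mark of each arc to its starting corner. We call the result the \emph{half-plane}.

For $r\ge1$, \emph{line $r$} consists of the vertices of label $-r$ with no ancestor of that label. Line $0$ consists of the roots. For even $r\ge2$, the \emph{strip} of height $r$ is the sequence of trees truncated at line $r$. Its vertices outside lines $0$ and $r$ are called \emph{interior}. By the branching property, the trees rooted on line $r$ form a new half-plane, independent of the strip.

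Labels change by at most one along the contour. Hence an arc starting in a tree rooted on line $r$ ends in such a tree. Any other arc ends in the strip, possibly on line $r$. So the strip determines the structure of every set of interior vertices. For $z$ on line $r$, write $\Lambda(z)=\Lambda^+(z)+\Lambda^-(z)$ for the contributions of the strip and of the new half-plane.

Let $\gamma_0,\gamma_1,\dots$ be the chain from the first corner of a given root. Define
\[
 T_r=2\Lambda(\gamma_0)+\Lambda(\gamma_1)+\inf\bigl\{\Delta_S(\gamma_1,u)+\Lambda(u)+2\Lambda^+(z)\bigr\}.
\]
The infimum runs over finite sets $S\ni\gamma_1$ of interior vertices, vertices $u\in S$, and neighbours $z$ of $u$ on line $r$. Define $T_r^W$ in the same way, but allow in $S$ only vertices that are joined to $\gamma_1$ by an interior path of length at most $W$.

\begin{lemma}\label{le:lln}
There is $\chi<\infty$ such that $T_r/r\to\chi$ in probability as $r\to\infty$ along even integers. For each $\eta>0$ there is $B$ such that $\PP(T_r^{Br}\le(\chi+\eta)r)\to1$.
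\end{lemma}

\begin{proof}
For $W\ge r$ we have $T_r\le T_r^W\le2\sum_{i\le r}\Lambda(\gamma_i)$. This bound is integrable, for the following reason. The vertex $\gamma_i$ has a geometric number of corners. The arcs arriving at a corner of label $l$ come from a run of corners of label $l+1$ that is not interrupted by the label $l$. Explore the contour in either direction. At each corner of label $l+1$, the next step leads to a new child of label $l$ with conditional probability bounded below. So these runs have geometric tails.

Consider heights $r$ and $r'$. Choose nearly optimal $S,u,z$ for $T_r$ as a function of the first strip. Let $T'_{r'}$ be the crossing time from $z$ in the half-plane below line $r$. It is independent of the first strip and distributed like $T_{r'}$. Let $S',u',z'$ be nearly optimal for it, and let $\gamma_1'$ be its starting vertex. By \eqref{eq:edge},
\[
 \Delta_{S\cup\{z\}\cup S'}(\gamma_1,u')\le\Delta_S(\gamma_1,u)+\Lambda(u)+2\Lambda^+(z)+2\Lambda^-(z)+\Lambda(\gamma_1')+\Delta_{S'}(\gamma_1',u').
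\]
Thus $T_{r+r'}\le T_r+T'_{r'}$, and $\EE T_r/r$ converges to its infimum $\chi$.

Given $\eta$, dominated convergence provides $r_0$ and $W$ with $\EE T_{r_0}^W\le(\chi+\eta/2)r_0$. Iterate the construction above, and take $B=(W+2)/r_0+1$. Then $T_r^{Br}$ is at most a sum of $\lfloor r/r_0\rfloor$ independent copies of $T_{r_0}^W$, plus a remainder of bounded expectation. The law of large numbers gives the second claim.

It also gives $\EE(T_r/r-\chi)_+\to0$. Since $\EE T_r/r\ge\chi$, the first claim follows.
\end{proof}

\subsection{Strips in positive genus}

By Proposition~\ref{pro:quad} we may take $\mQ_n$ to be encoded by $\mU_n$. Give the root vertex $o$ of $\mU_n$ the label $0$, and put $H=d(o,v_*)$. For $1\le j<H$, let $A_j$ be the component of $o$ in the subgraph of $\mU_n$ induced by the labels greater than $-j$. Let $\partial_j$ be the set of vertices outside $A_j$ that are adjacent to it in $\mU_n$.

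Suppose that $A_j$ contains the kernel or is disjoint from it. Then all edges leaving $A_j$ are bridges. Each leads to a \emph{branch piece} rooted in $\partial_j$, which occupies an interval of the contour. In the first case all these pieces are trees. In the second case exactly one has genus $g$ and the others are trees. As in the half-plane, $\partial_j$ separates $o$ in $\mQ_n$ from $v_*$ and from the non-root vertices of the pieces.

For even $r$, call $(j,r)$ \emph{regular} if the following hold:
\begin{itemize}
\item the vertices of label $-j$ are black, and $H\ge j+2r$;
\item the kernel is contained in $A_j$ or is disjoint from $A_{j+r}$.
\end{itemize}
The pieces rooted in $\partial_j$, truncated at $\partial_{j+r}$, then form a sequence of $K=|\partial_j|$ marked trees. We again call it the strip. Let $\PP_K$ be the law of $K$ independent marked copies of $\tau_\bullet$ truncated at line $r$.

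\begin{lemma}\label{le:contig}
Let $j/n^{1/4}$ and $r/n^{1/4}$ have positive limits. For each $\theta>0$ there are $A,C>0$ such that, for large $n$ and any sets $\mathcal B_K$ of strips,
\[
 \PP\bigl((j,r)\text{ is regular and the strip lies in }\mathcal B_K\bigr)\le\theta+C\sup_{K\le A\sqrt n}\PP_K(\mathcal B_K).
\]
The sets may also depend on additional independent randomness.
\end{lemma}

\begin{proof}
Put $K'=|\partial_{j+r}|$.

Suppose first that the kernel is disjoint from $A_{j+r}$. Then $\mU_n$ consists of a tree truncated at line $j+r$, a one-face map of genus $g$ attached at one of the $K'$ vertices of this line, and trees attached at the others. Since $u_m\le Cu_n$ for $m\le n$, \eqref{eq:size} bounds the probability in question by
\[
 C\,\EE\bigl[K'e^{-cK'/\sqrt n};\ \text{strip}\in\mathcal B_K\bigr]\le C\sqrt n\;\PP(K\ge1,\ \text{strip}\in\mathcal B_K).
\]
Here both expressions refer to an unconditioned tree $\tau_a$, summed over the two colours $a$. By \eqref{eq:depth}, the right-hand side is at most $C/A+C\sup_{K\le A\sqrt n}\PP_K(\mathcal B_K)$.

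Suppose next that the kernel lies in $A_j$. Call $\mU_n$ truncated at $\partial_j$ the \emph{top}, and include a factor $R_\bullet^K$ in its weight. The weight of $\mU_n$ is then the weight of the top times the probability of the $K$ attached trees.

Let $A\ge1$. If $K\le A\sqrt n$, these trees have total size at most $A^2n$ with probability bounded below. So the tops with at most $n$ edges and $K\le A\sqrt n$ have total weight at most
\begin{equation}\label{eq:tops}
 C\sum_{m\le2A^2n}u_m\le CA^{2\beta+6}\,n\,u_n .
\end{equation}
If $K>A\sqrt n$, then by \eqref{eq:size} the trees have the required total size with probability at most $Ce^{-cA}/n$. Summing over dyadic ranges of $K$ shows that the event $K>A\sqrt n$ has small probability when $A$ is large.

The trees rooted on $\partial_{j+r}$ contain the ball of radius $r$ around $v_*$, apart from its centre. The measure on $\bS_g$ has full support. So for small $\delta$ these trees have at least $\delta n$ edges, except on an event of small probability. Given the top and the strip, any prescribed size of at least $\delta n$ has probability at most $C/(\delta n)$, by \eqref{eq:size}. Multiplying this by \eqref{eq:tops} and by $\sup\PP_K(\mathcal B_K)$, and dividing by $u_n$, gives the claim.
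\end{proof}

\subsection{Comparison below the systole}

\begin{lemma}\label{le:near}
On the event $H\le\sys(\mQ_n)/3$ we have $d^w(o,v_*)=\chi H+o_p(n^{1/4})$.
\end{lemma}

\begin{proof}
\emph{Position of the kernel.} Let $v$ be a kernel vertex. Choose two corners at $v$ that are separated by kernel edges on both sides. Their chains form a closed walk of length $2d(v,v_*)$. It is homotopic to a simple closed curve that meets $\mU_n$ only in $v$.

If this curve bounded a disc, the disc would contain a kernel edge. As the kernel has no leaves, it would contain a cycle of $\mU_n$. This is impossible in a one-face map. Hence $d(v,v_*)\ge\sys(\mQ_n)/2$. On our event all kernel labels are therefore positive, and each $A_j$ either contains the kernel or is disjoint from it.

\emph{Choice of strips.} Fix $0<\eta<1/4$, and take $B\ge2\chi+1$ as in Lemma~\ref{le:lln}. Below we discard events whose probability can be made arbitrarily small. By Lemma~\ref{le:top}(2), there is $\delta>0$ such that every $\partial_j$ with $\eta n^{1/4}\le j\le H-\eta n^{1/4}$ has diameter at least $\delta n^{1/4}$.

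Let $r\sim\varepsilon n^{1/4}$ be even, where $\varepsilon<\min(\eta,\delta/(2B+10))$. Divide the above range of $j$ into consecutive intervals $[j,j+r]$ that start at black levels, leaving a remainder of length at most $r+2$. There are $O_p(1)$ intervals. All are regular, except possibly the one in which the kernel joins $A_j$. By Lemma~\ref{le:contig}, it suffices to verify the properties (a) and (b) below under $\PP_K$ with $K\le A\sqrt n$.

Call every $\lceil\xi\sqrt n\rceil$-th root of the strip a \emph{reference root}, starting with the first. Write $\gamma_1(i)$ for the first step of the chain from the root $i$. For small $\xi$ we may assume:
\begin{itemize}
\item[(a)] Every vertex of $\partial_{j+2}$ is joined to $\gamma_1(i)$, for some reference root $i$, by an interior path of length at most $3\eta r$.
\end{itemize}
Indeed, by \eqref{eq:depth} and the law of large numbers, w.h.p.\ at most $C\xi\sqrt n$ vertices of $\partial_{j+2}$ lie between any two consecutive reference roots. Call such a vertex \emph{deep} if its tree reaches $\eta r$ levels further down. By \eqref{eq:depth}, a given gap contains two deep vertices with probability $O(\xi^2)$. There are $O(1/\xi)$ gaps.

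If a gap has at most one deep vertex, then the chain of each of its vertices merges within $\lceil\eta r\rceil$ steps with the chain of one of the two neighbouring reference roots. Use the left one for vertices up to and including the deep vertex, and the right one for those after it. This proves (a).

For distinct reference roots $i,i'$, list the $K$ trees cyclically, starting with $i'$. Extend the list on both sides by independent trees, and take $i$ as the given root. This is the strip of a half-plane. The number of pairs is bounded, so by Lemma~\ref{le:lln} we may assume:
\begin{itemize}
\item[(b)] For all such pairs, $T_r\ge(\chi-\eta)r$ and $T_r^{Br}\le(\chi+\eta)r$.
\end{itemize}

By (a) and the lower bound on the diameter of $\partial_{j+2}$, each reference root $i$ has a reference root $i'$ at distance greater than $(B+3)r$. Within the $K$ truncated trees, the arcs of $\mQ_n$ and those of the half-plane differ only at vertices on or adjacent to the first $r$ steps of the chain from $i'$. So the two maps agree at $i$, and at all vertices that are reached from $\gamma_1(i)$ by interior paths of length at most $Br$.

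\emph{Upper bound.} From any vertex of $\partial_j$, follow its chain to $\partial_{j+2}$ and use (a) to reach some $\gamma_1(i)$. By Lemma~\ref{le:paths} this costs at most $C\eta r$. By (b) and $d^w\le\Delta_S$, some vertex of $\partial_{j+r}$ is within $d^w$-distance $(\chi+\eta)r$ of $\gamma_1(i)$. We cross the irregular interval and the two ends along chains. This gives
\[
 d^w(o,v_*)\le\chi H+C\eta\,(H+n^{1/4}).
\]

\emph{Lower bound.} Let $\Gamma$ be a path of minimal weight in the core between the projections of $o$ and $v_*$. Its consecutive vertices are at $d$-distance two. Its ends are within distance $o_p(n^{1/4})$ of $o$ and $v_*$. Put $s=\varrho(\mQ_n)+20=o_p(r)$.

For a regular interval, let $\Gamma_j$ be the following part of $\Gamma$. It starts at the last vertex within distance $s$ of $\partial_{j+2}$, and ends at the first subsequent vertex within distance $s$ of $\partial_{j+r}$. By the separation property these parts exist and are disjoint for different intervals. Moreover, all vertices within distance $s-2$ of $\Gamma_j$ are interior to the strip.

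We claim that $w(\Gamma_j)\ge(\chi-C\eta)r$. We may assume $w(\Gamma_j)\le\chi r$. Join the start of $\Gamma_j$ to $\partial_{j+2}$ in at most $s$ steps, and from there to some $\gamma_1(i)$ by (a). Join its end to $\partial_{j+r}$ in at most $s$ steps. Let $S$ consist of the interior vertices of the strip on these paths, together with the $(s-2)$-neighbourhood of $\Gamma_j$.

All of $S$ is within interior distance $Br$ of $\gamma_1(i)$. Hence $S$ is a candidate in the definition of $T_r$. Lemmas~\ref{le:paths} and~\ref{le:local} give $T_r\le w(\Gamma_j)+C\eta r$, and (b) proves the claim. Summing over the intervals yields
\[
 d^w(o,v_*)\ge\chi H-C\eta\,(H+n^{1/4}).
\]
The constants in the two bounds do not depend on $\eta$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:fpp}]
Given the unrooted quadrangulation, the root edge and $v_*$ are independent. Both of their laws converge to the measure on $\bS_g$, which has full support. The vertex $o$ is an end of the root edge.

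Sample a large fixed number of independent root edges and pointed vertices, and apply Lemma~\ref{le:near} to every pair. With probability close to one, each of the two samples forms a fine net. So Lemma~\ref{le:paths} gives
\[
 \max\bigl\{|d^w(u,v)-\chi d(u,v)|:\ d(u,v)\le\sys(\mQ_n)/4\bigr\}=o_p(n^{1/4}).
\]
Geodesics for either metric have $d$-length $O_p(n^{1/4})$, uniformly. By Lemma~\ref{le:top}(1), they can be cut into $O_p(1)$ parts of $d$-length at most $\sys(\mQ_n)/4$. Cutting $d$-geodesics gives $d^w\le\chi d+o_p(n^{1/4})$, and cutting $d^w$-geodesics gives the reverse inequality.

Finally, $d\le2d^w$ on the core implies $\chi\ge1/2$. The definition of $\chi$ does not involve $g$.
\end{proof}

\section{Transfer to decorated cores}\label{sec:transfer}

\subsection{The core of the weighted quadrangulation}

Let $\mathcal C$ be the set of unrooted $3$-connected maps of genus $g$ and face-width at least $2g+3$. Put
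\[
 \wt(\fc)=\frac{t^{\ve(\fc)}z(t)^{\ed(\fc)}}{|\Aut\fc|},\qquad q_k=\sum_{\fc\in\mathcal C,\ \ed(\fc)=k}\wt(\fc).
\]
By Lemma~\ref{le:top}, w.h.p.\ $\mQ_N$ has a core $\fc_N\in\mathcal C$. Let $S_k$ be a sum of $k$ independent copies of the patch size $X$, and put $\mu=\EE X$. Then
\begin{equation}\label{eq:source}
 \PP(\fc_N=\fc)=\wt(\fc)\,\PP(S_{\ed(\fc)}=N)/m_N .
\end{equation}
Here $m_N$ is the sum of $t^{\ve(M)}y^N/|\Aut M|$ over all maps $M$ of genus $g$ with $N$ edges. Removing the root and the pointed vertex in Proposition~\ref{pro:quad} gives $m_N\sim cN^\beta$.

By \eqref{eq:patch}, the local limit theorem and \cite[Thm.~2.4]{Ber}, uniformly in $N$,
\begin{equation}\label{eq:llt}
 k^{2/3}\,\PP(S_k=N)=p\Bigl(\frac{N-\mu k}{k^{2/3}}\Bigr)+o(1),\qquad
 \PP(S_k=N)\le\frac{Ck}{(k^{2/3}+|N-\mu k|)^{5/2}} .
\end{equation}
The function $p$ is a $3/2$-stable density. It is positive, and its Fourier transform has no zeros.

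Part (2) of the next lemma is a variant of \cite[Lem.~6.1]{Stu26} that needs no asymptotics for the individual $q_k$.

\begin{lemma}\label{le:wiener}
\begin{enumerate}
\item For any constants $\mu',C'>0$,
\[
 \lim_{A\to\infty}\limsup_{n\to\infty}\ n^{-\beta}\sum_{\substack{k\le C'n\\|n-\mu'k|>An^{2/3}}}\frac{k\,q_k}{(k^{2/3}+|n-\mu'k|)^{5/2}}=0 .
\]
\item There is $\kappa>0$ with the following property. If $F:\mathcal C\to[0,1]$ satisfies $\EE F(\fc_N)\to\alpha$, then
\[
 K^{-\beta-2/3}\sum_{\fc\in\mathcal C}\wt(\fc)F(\fc)\,\delta_{(\ed(\fc)-K)/K^{2/3}}
\]
converges vaguely to $\alpha\kappa$ times Lebesgue measure as $K\to\infty$.
\item There is $\zeta>0$ such that the maps in $\mathcal C$ with $k$ edges and $|\ve(\fc)-\zeta k|>k^{3/5}$ have total weight $O(\exp(-k^{1/11}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sum \eqref{eq:source} with $N=\lfloor\mu K\rfloor$ and use the positivity of $p$. This gives
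\begin{equation}\label{eq:window}
 \sum_{|k-K|\le K^{2/3}}q_k\le CK^{\beta+2/3}.
\end{equation}
In (1), the terms with $k\le n/(2\mu')$ therefore add up to $O(n^{\beta+2-5/2})$. Group the other terms into windows of length $n^{2/3}$. The $i$-th window away from $n/\mu'$ contributes $O(n^\beta i^{-5/2})$. This proves (1).

By \eqref{eq:window}, the measures in (2) are vaguely relatively compact, and any limit $\nu$ has uniformly bounded mass on unit intervals. Take $N=\lfloor\mu(K+\theta K^{2/3})\rfloor$ in \eqref{eq:source}. By \eqref{eq:llt} and (1),
\[
 \int p(\mu(\theta-x))\,\nu(\mathrm dx)=c\alpha\qquad\text{for all }\theta\in\mathbb R,
\]
with $c$ independent of $F$. Set $\kappa=c\mu$ and $\nu'=\nu-\alpha\kappa\,\mathrm{Leb}$. For any continuous $\psi$ of compact support, $\nu'*\psi$ is a bounded function whose convolution with $p(\mu\,\cdot)$ vanishes. The translates of $p(\mu\,\cdot)$ span a dense subspace of $L^1$ by Wiener's theorem \cite{Wie}. Hence $\nu'=0$.

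For (3), let the vertex weight $s$ vary near $t$. The kernel decomposition in the proof of Proposition~\ref{pro:quad} gives $m_N(s)\le CN^C$, uniformly in $s$. The mean patch size is locally bounded in $s$. Summing \eqref{eq:source} over $N\le Ck$ and using Markov's inequality therefore gives $q_k(s)\le Ck^C$.

Take $s=te^\theta$ and $\zeta=-tz'(t)/z(t)$. Then
\[
 \sum_{\ed(\fc)=k}\wt(\fc)\,e^{\theta\ve(\fc)}\le Ck^C\bigl(z(t)/z(te^\theta)\bigr)^k=Ck^Ce^{\zeta\theta k+O(\theta^2k)} .
\]
The choices $\theta=\pm k^{-1/2}$ give (3). We have $\zeta>0$ because $\ed(\fc)\le3\ve(\fc)+6g$.
\end{proof}

We also need the exchangeability argument of \cite[Lem.~5.3 and Cor.~6.2]{ABW}, see also \cite[Lem.~5.3]{Stu26}, in the following form. Consider a Gromov--Hausdorff tight sequence of spaces, each with a list of points. Suppose that these points carry masses that are exchangeable given the space and the list, and that the largest mass is $o_p(1)$ times the total. Then the normalised mass measure is at Prokhorov distance $o_p(1)$ from the uniform law on the list.

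Let $\mathbf X(\fc)$ be the vertex set of $\fc$ with the metric $\ed(\fc)^{-1/4}d_{Q(\fc)}$ and the stationary distribution of $\fc$.

\begin{lemma}\label{le:sourcecore}
The cores $\fc_N$ have the following properties.
\begin{enumerate}
\item For some $\lambda>0$ independent of $g$, the space $\mathbf X(\fc_N)$ with distances multiplied by $\lambda$ converges in law to $\bS_g$.
\item In $\mathbf X(\fc_N)$, the uniform law on the vertices is at Prokhorov distance $o_p(1)$ from the stationary distribution.
\item For independent edge weights distributed like $w$, we have $\max|d^w-\chi d_{Q(\fc_N)}|=o_p(\ed(\fc_N)^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{le:wiener}(1), $\ed(\fc_N)/N\to1/\mu$ in probability. The submap $Q(\fc_N)$ is isometric in $\mQ_N$, so (3) follows from Theorem~\ref{te:fpp}.

All patches have diameter $o_p(N^{1/4})$ by Lemma~\ref{le:top}(3). As the limiting measure has no atoms, they also have size $o_p(N)$. They are exchangeable given the core. Taking their numbers of edges as masses, Proposition~\ref{pro:quad} gives (1).

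Now take their numbers of interior black vertices as masses. The counting measure on these vertices, divided by $N$, is asymptotically a multiple of the stationary distribution. By Proposition~\ref{pro:quad}, the same holds for the counting measure on all black vertices. The difference is the counting measure on the vertices of $\fc_N$, which has mass of order $N$. This gives (2).
\end{proof}

\subsection{Decorated cores}

An \emph{edge piece} is a random connected graph with two poles. A \emph{vertex piece} is a random connected graph with one pole. Each carries a measure on its vertices, with integer total masses denoted by $X'$ and $Y$ respectively. The \emph{height} of a piece is the largest distance from a vertex to the set of poles. We assume:
\begin{itemize}
\item[(H1)] $\PP(X'=j)\sim cj^{-5/2}$. Moreover, either $Y\ge1$ and $\PP(Y=j)\sim c'j^{-5/2}$, or $Y=0$ and $X'\ge1$.
\item[(H2)] The distance $w$ between the poles of an edge piece has a finite exponential moment.
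\item[(H3)] The probability that a piece has mass at most $n^{7/10}$ and height at least $n^{1/5}$ is $O(\exp(-n^c))$.
\end{itemize}
Choose $\fc\in\mathcal C$ with weight $\wt(\fc)$. Replace its edges by independent edge pieces, and attach independent vertex pieces at its vertices. Restrict to total mass $n$ and normalise. This defines a random graph $\mD_n$. Let $\mu_{\mD_n}$ be its mass measure divided by $n$.

\begin{proposition}\label{pro:decorated}
Under \textup{(H1)--(H3)} there is $a>0$, independent of $g$, such that
\[
 (\mD_n,an^{-1/4}d_{\mD_n},\mu_{\mD_n})\convd\bS_g .
\]
The face-width of the core of $\mD_n$ has order $n^{1/4}$ in probability.
\end{proposition}

\begin{proof}
\emph{The core.} Write $k=\ed(\fc)$. By (H1) we have $k=O(n)$. The law of the core is proportional to $\wt(\fc)P_n(\fc)$, where $P_n(\fc)$ is the probability of total mass $n$.

Put $\mu'=\EE X'+\zeta\,\EE Y$. If $|\ve(\fc)-\zeta k|\le k^{3/5}$, then $P_n(\fc)$ satisfies both estimates in \eqref{eq:llt}, with $\mu'$ in place of $\mu$ and another stable density. This follows by convolving the estimates for the edges and for the vertices. The other cores are negligible. For $k\ge\log^{12}n$ this is Lemma~\ref{le:wiener}(3). For smaller $k$ we use
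\begin{equation}\label{eq:crude}
 P_n(\fc)\le Ck^{7/2}n^{-5/2},
\end{equation}
which holds because some piece must have mass at least $n/(2k)$.

By Lemma~\ref{le:wiener}(1) and~(2), the normalising constant has order $n^\beta$, and $k=n/\mu'+O_p(n^{2/3})$. Furthermore, whenever $\EE F(\fc_N)\to\alpha$, the expectation of $F$ at the core of $\mD_n$ also tends to $\alpha$. Apply this to bounded continuous functions of $\mathbf X(\fc)$, and to the probabilities, given $\fc$, of the exceptional events in Lemma~\ref{le:sourcecore}. All three statements of that lemma then hold for the core of $\mD_n$.

The proof of Lemma~\ref{le:top}(1) now gives the lower bound on the face-width. The diameter gives the upper bound.

From now on we condition on the core. We may assume that $P_n(\fc)\ge cn^{-2/3}$. We may also assume that $\fc$ has graph diameter $O(n^{1/4})$, because its graph distance is at most $d^w$.

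\emph{Distances.} On the core, $d_{\mD_n}$ is the first-passage metric $d^w$ for the pole distances $(w_e)$. These are independent only before conditioning on the total mass. To remove the conditioning, select each edge independently with probability $\delta$. Let $(\tilde w_e)$ be obtained by resampling the weights of the selected edges.

Consider first the unconditioned law. By Chernoff's inequality along graph geodesics, $d^w\le Cn^{1/4}$ outside an event of probability $O(\exp(-n^c))$. So the $d^w$-geodesics have at most $Cn^{1/4}$ edges. They are independent of the selection and of the new weights. A second application of Chernoff's inequality gives $d^{\tilde w}\le d^w+C\delta n^{1/4}$. By symmetry,
\[
 \max|d^w-d^{\tilde w}|\le C\delta n^{1/4}
\]
outside an event of probability $O(\exp(-n^c))$. This bound survives conditioning on the total mass.

Given the selection, the original pieces on the selected edges are independent of $\tilde w$ and of the other pieces. Their total mass takes any given value with probability $O((\delta n)^{-2/3})$, unless fewer than $\delta k/2$ edges are selected, which is exponentially unlikely. So events concerning $\tilde w$ that have probability $o(1)$ still have probability $o(1)$ after conditioning. Hence Lemma~\ref{le:sourcecore}(3) applies to $\tilde w$. Letting $\delta\to0$ gives
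\[
 \max_{u,v\in\fc}|d_{\mD_n}(u,v)-\chi\,d_{Q(\fc)}(u,v)|=o_p(n^{1/4}).
\]

\emph{The pieces.} Use a union bound over the pieces, and the local limit theorem for the remaining ones. This shows that after conditioning, some piece has mass above $n^{7/10}$ with probability $O(n\cdot n^{-21/20})$. By (H3), w.h.p.\ all heights are then below $n^{1/5}$.

The edge pieces are exchangeable, and so are the vertex pieces. So $\mu_{\mD_n}$ is asymptotically a convex combination of the stationary distribution and the uniform vertex law of $\fc$. These two measures are asymptotically equal by Lemma~\ref{le:sourcecore}(2). The claim follows with $a=\lambda(\mu')^{1/4}/\chi$.
\end{proof}

\section{Scaling limits of graphs and maps}\label{sec:main}

\subsection{Graphs}

We use the following enumerative results.

Let $\mathcal G(x)$ be the exponential generating series of vertex-rooted connected planar graphs, and let $\rho$ be its radius of convergence. A \emph{graph network} is a connected simple graph with two poles that is a single edge, or becomes $2$-connected and planar when the edge between the poles is added. Let $\mathcal N(x)$ be the exponential generating series of graph networks, counted by their non-pole vertices. Then $t:=\mathcal G(\rho)$ is the radius of convergence of $\mathcal N$, and both series have a unique dominant singularity of type $3/2$ \cite{BGW,GN}.

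The number of connected graphs on $n$ labelled vertices that embed in the surface of genus $g$ is asymptotic to $cn^\beta\rho^{-n}n!$. For $g\ge1$, all but a vanishing proportion of them have genus $g$ and face-width at least $2g+3$ \cite{BG,CFGMN}.

Finally, we use the diameter bounds of \cite{CFGN}. For small $\varepsilon>0$, a uniform connected planar graph with $j$ vertices has diameter above $j^{1/4+\varepsilon}$ with probability $O(\exp(-j^c))$. The same holds for uniform planar maps and uniform non-separable planar maps with $j$ edges.

\begin{proof}[Proof of Theorem~\ref{te:graphs} and Corollary~\ref{co:width}]
We may condition $\mG_n$ on having genus $g$ and face-width at least $2g+3$. Such a graph arises from a core in $\mathcal C$, unique up to reflection. The edges of the core are replaced with graph networks, and a rooted connected planar graph is attached at every vertex.

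Let the vertex piece be a rooted connected planar graph with the Boltzmann law of parameter $\rho$, with unit mass on each vertex. Let the edge piece be a graph network with the Boltzmann law of parameter $t$, with independent vertex pieces at its non-pole vertices. The number of our graphs, multiplied by $\rho^n/n!$, equals
\begin{equation}\label{eq:count}
 \frac12\sum_{\fc\in\mathcal C}\wt(\fc)\Bigl(\frac{\mathcal N(t)}{z(t)}\Bigr)^{\ed(\fc)}P_n(\fc).
\end{equation}
The masses have probability generating functions $\mathcal G(\rho x)/t$ and $\mathcal N(\mathcal G(\rho x))/\mathcal N(t)$. Hence (H1) holds.

We claim that $\mathcal N(t)=z(t)$. We know that \eqref{eq:count} has order $n^\beta$, where $\beta\ge-1$. If $\mathcal N(t)<z(t)$, it would be $O(n^{-5/2})$ by \eqref{eq:window} and \eqref{eq:crude}. If $\mathcal N(t)>z(t)$, its sum over $n\le CK$ would grow exponentially in $K$, by Lemma~\ref{le:wiener}(2) with $F=1$ and Markov's inequality. This proves the claim. So the conditioned graph is distributed like $\mD_n$.

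To verify (H2), take a graph network with pole distance at least $k\ge2$. Embed it in the plane together with the edge between its poles. A face next to this edge has at least $k-1$ further vertices on its boundary. Insert a new vertex in this face, and join it to both poles and to any subset of these vertices. This produces at least $2^{k-1}$ graph networks with a marked vertex, and each of them determines the original network. Hence
\[
 t\,2^{k-1}\,\mathcal N(t)\,\PP(w\ge k)\le t\,\mathcal N'(t)<\infty .
\]

To verify (H3), note that a vertex piece of mass $j$ is a uniform rooted connected planar graph. Adding the edge between the poles to an edge piece of mass $j$ gives a connected planar graph on $j+2$ vertices. Its diameter is at least the height of the piece. Its law has density $O(j^C)$ with respect to the uniform law. Only masses with $n^{1/5}\le j\le n^{7/10}$ matter, and for these $j^{1/4+\varepsilon}<n^{1/5}$ if $\varepsilon$ is small. So (H3) follows from the diameter bound.

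Proposition~\ref{pro:decorated} now gives the theorem and the statement on the face-width. The statement on the diameter follows because the diameter is continuous in the Gromov--Hausdorff topology.
\end{proof}

\subsection{Maps}

\begin{proof}[Proof of Theorem~\ref{te:maps}]
In both families the face-width is at least $2g+3$ w.h.p.\ \cite{BGR}. Take $t=1$ and trivial vertex pieces of mass zero. Then $y=1/12$ and $y\mathcal M^2=4/27$. So $z(1)$ is the total weight of the patches at edge weight $1/12$, and also the total weight of the networks at edge weight $4/27$.

As edge pieces, use patches for general maps and networks for non-separable maps. Let each edge give mass $1/2$ to both of its ends. Conditioned on its face-width, $\mathsf M_n$ is then distributed like $\mD_n$.

Condition (H1) is \eqref{eq:patch} for patches. For networks it follows from the number $2(3j-3)!/(j!\,(2j-1)!)$ of rooted non-separable planar maps with $j$ edges.

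The pole distance of a patch is that of its underlying network, so it has the same law in both cases. The insertion argument above gives (H2), with $(1+4/27)^{k-1}$ in place of $2^{k-1}$. Condition (H3) follows as before, by adding the edge between the poles and using the diameter bounds for planar maps. Proposition~\ref{pro:decorated} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABW} L.~Addario-Berry and Y.~Wen. Joint convergence of random quadrangulations and their cores. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.

\bibitem{AFL} M.~Albenque, \'E.~Fusy and T.~Leh\'ericy. Random cubic planar graphs converge to the Brownian sphere. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{BHL} V.~Beffara, C.~B.~Huynh and B.~L\'ev\^eque. Scaling limits for random triangulations on the torus. Preprint, 2019.

\bibitem{BG} E.~A.~Bender and Z.~Gao. Asymptotic enumeration of labelled graphs by genus. \emph{Electron. J. Combin.} 18, 2011.

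\bibitem{BGR} E.~A.~Bender, Z.~Gao and L.~B.~Richmond. Almost all rooted maps have large representativity. \emph{J. Graph Theory} 18, 1994.

\bibitem{BGW} E.~A.~Bender, Z.~Gao and N.~C.~Wormald. The number of labeled 2-connected planar graphs. \emph{Electron. J. Combin.} 9, 2002.

\bibitem{Ber} Q.~Berger. Notes on random walks in the Cauchy domain of attraction. \emph{Probab. Theory Related Fields} 175, 2019.

\bibitem{Bet10} J.~Bettinelli. Scaling limits for random quadrangulations of positive genus. \emph{Electron. J. Probab.} 15, 2010.

\bibitem{Bet12} J.~Bettinelli. The topology of scaling limits of positive genus random quadrangulations. \emph{Ann. Probab.} 40, 2012.

\bibitem{BJM} J.~Bettinelli, E.~Jacob and G.~Miermont. The scaling limit of uniform random plane maps, via the Ambj{\o}rn--Budd bijection. \emph{Electron. J. Probab.} 19, 2014.

\bibitem{BM} J.~Bettinelli and G.~Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.

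\bibitem{CFGMN} G.~Chapuy, \'E.~Fusy, O.~Gim\'enez, B.~Mohar and M.~Noy. Asymptotic enumeration and limit laws for graphs of fixed genus. \emph{J. Combin. Theory Ser. A} 118, 2011.

\bibitem{CFGN} G.~Chapuy, \'E.~Fusy, O.~Gim\'enez and M.~Noy. On the diameter of random planar graphs. \emph{Combin. Probab. Comput.} 24, 2015.

\bibitem{CMS} G.~Chapuy, M.~Marcus and G.~Schaeffer. A bijection for rooted maps on orientable surfaces. \emph{SIAM J. Discrete Math.} 23, 2009.

\bibitem{CLG} N.~Curien and J.-F.~Le~Gall. First-passage percolation and local modifications of distances in random triangulations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52, 2019.

\bibitem{FS} P.~Flajolet and R.~Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

\bibitem{GN} O.~Gim\'enez and M.~Noy. Asymptotic enumeration and limit laws of planar graphs. \emph{J. Amer. Math. Soc.} 22, 2009.

\bibitem{Kri} M.~Krikun. Local structure of random quadrangulations. arXiv:math/0512304.

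\bibitem{LG} J.-F.~Le~Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41, 2013.

\bibitem{Leh} T.~Leh\'ericy. First-passage percolation in random planar maps and Tutte's bijection. \emph{Electron. J. Probab.} 27, 2022.

\bibitem{Mie08} G.~Miermont. Invariance principles for spatial multitype Galton--Watson trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 44, 2008.

\bibitem{Mie13} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210, 2013.

\bibitem{MT} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem{RV} N.~Robertson and R.~Vitray. Representativity of surface embeddings. In \emph{Paths, Flows, and VLSI-Layout}. Springer, 1990.

\bibitem{Stu24} B.~Stufler. The scaling limit of random cubic planar graphs. \emph{J. Lond. Math. Soc.} 110, 2024.

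\bibitem{Stu26} B.~Stufler. Non-bijective scaling limits and phase transitions of planar maps. arXiv:2608.21063.

\bibitem{Wie} N.~Wiener. Tauberian theorems. \emph{Ann. of Math.} 33, 1932.

\end{thebibliography}

\end{document}
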